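\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{theoremain}{Main Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem*{sumformula}{Sum Formula}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\tw}{\mathcal B}
\newcommand{\g}{\mathfrak g}

\title[Twisted cocycle for IETs: Simplicity and sum of exponents]{Twisted cocycle for interval exchange transformations: Simplicity and sum of the Lyapunov exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analog of the Kontsevich--Zorich conjecture for the twisted cocycle of interval exchange transformations, answering a question of Rajabzadeh and Safaee. For every Rauzy class and every measure on the torus of twist parameters that is invariant under Rauzy moves, we find the exact multiplicity of the zero exponent. We show that the nonzero exponents are simple unless the twist has order two, and that this exception is necessary. For the Haar measure on the torus of absolute characters we also compute the sum of the positive exponents. After normalization it is an explicit rational number, equal to $2/9$ and $1/4$ for the two strata of genus two.
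\end{abstract}

\maketitle

\section{Introduction}

The growth of Birkhoff sums over a typical interval exchange transformation (IET) is governed by the Lyapunov exponents of the Zorich cocycle \cite{Zor96}. Three theorems describe these exponents in genus $g$. Exactly $2g$ of them are nonzero (Forni \cite{For02}), the nonzero ones are simple (Avila and Viana \cite{AV07}), and the positive ones add up to a quantity computed by Eskin, Kontsevich and Zorich \cite{EKZ}.

For twisted Birkhoff sums, and hence for spectral measures, the same role is played by the twisted cocycle $\tw$ of Bufetov and Solomyak \cite{BS20}; Forni \cite{For22} introduced a counterpart over the Teichm\"uller flow. This cocycle takes values in $\mathrm{GL}(d,\C)$ and depends on a twist parameter $\zeta\in\T^d$, which is itself moved by the Zorich cocycle. The principal invariant measure is built from the Zorich measure $\mu_Z$ and the Haar measures on certain subtori $\T^{2g}_\pi\subset\T^d$. For this measure, Rajabzadeh and Safaee proved that the top exponent is positive when $g\ge2$ \cite{RS23}. They then showed \cite{RS25} that the spectrum has the form
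\[
\chi_1\ge\dots\ge\chi_{g-1}\ge\underbrace{0=\dots=0}_{\kappa+1}\ge-\chi_{g-1}\ge\dots\ge-\chi_1,
\]
where $\kappa$ is the number of singularities. In \cite{RS23} they asked whether there is a $(2g-2)$-dimensional invariant subbundle with simple, nonzero spectrum. Their results settle this for $g\le 2$. For $g\ge3$ they leave open even whether $\chi_2>0$.

In this paper we prove twisted versions of all three theorems. Let $\mathfrak R$ be a Rauzy class on $d=2g+\kappa-1$ letters. An \emph{invariant family} is a collection $\nu=(\nu_\pi)_{\pi\in\mathfrak R}$ of probability measures on $\T^d$ such that the Rauzy--Veech matrix of each arrow $\pi\to\pi'$ sends $\nu_\pi$ to $\nu_{\pi'}$. The measure $\mu_Z\otimes\nu:=\sum_\pi\mu_Z|_{\Delta_\pi}\times\nu_\pi$ is then invariant under the toral Zorich cocycle. All the measures of \cite{RS23,RS25}, continuous or atomic, have this form.

A twist $\zeta$ is a character of the suspension surface punctured at its singularities. Let $a_1,\dots,a_\kappa\in\R/\Z$ be its values on small positive loops around them. Then $\sum a_j=0$, and $\T^{2g}_\pi$ is the set where all $a_j$ vanish. Writing $\{\cdot\}$ for the fractional part, put
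\begin{equation}\label{eq:r}
q_\pm(\zeta)=g-1+\sum_{j=1}^\kappa\{\pm a_j\},\qquad r(\zeta)=\min\{q_+(\zeta),q_-(\zeta)\}.
\end{equation}

\begin{theoremain}
Let $\mathfrak R$ be any Rauzy class and $\nu$ any invariant family. At $\mu_Z\otimes\nu$-almost every $(\lambda,\pi,\zeta)$ with $\zeta\ne0$, the cocycles $\tw$ and $(\tw^*)^{-1}$ have the same Lyapunov spectrum. With $r=r(\zeta)$, it has the form
\[
\chi_1\ge\dots\ge\chi_r>\underbrace{0=\dots=0}_{d-2r}>-\chi_r\ge\dots\ge-\chi_1 .
\]
If moreover $2\zeta\ne0$ in $\T^d$, then $\chi_1>\chi_2>\dots>\chi_r$.
\end{theoremain}

The condition $2\zeta\ne0$ cannot be dropped; see the appendix. For the two Haar families we obtain the following.

\begin{corollary}
\begin{enumerate}
\item For $\nu_\pi=m_{\T^{2g}_\pi}$ the exponents are almost everywhere constant, and
\[
\chi_1>\dots>\chi_{g-1}>\underbrace{0=\dots=0}_{\kappa+1}>-\chi_{g-1}>\dots>-\chi_1 .
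\]
\item For $\nu_\pi=m_{\T^d}$ and $\kappa\ge2$, the nonzero exponents are almost everywhere simple. Zero has multiplicity $1+|\kappa-2k|$, where $k=\sum_j\{a_j\}\in\{1,\dots,\kappa-1\}$.
\end{enumerate}
\end{corollary}

Part (1) answers the question of \cite{RS23}: over the natural extension, the Oseledets spaces of the nonzero exponents span the required subbundle. In part (2) zero has multiplicity at most $\kappa-1$. So the count $\kappa+1$, which a remark in \cite{RS25} extends to $m_{\T^d}$, does need the standing assumption $\zeta\in\T^{2g}_\pi$ made in the proofs there.

Let $m_1,\dots,m_\kappa\ge0$ be the orders of the singularities and $\theta_1$ the top exponent of the untwisted Zorich cocycle.

\begin{sumformula}
For $\nu_\pi=m_{\T^{2g}_\pi}$,
\begin{equation}\label{eq:sum1}
\frac{\chi_1+\dots+\chi_{g-1}}{\theta_1}=\frac1{12}\sum_{j=1}^\kappa\frac{m_j(m_j+2)}{m_j+1}.
\end{equation}
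For $\nu_\pi=m_{\T^d}$ and $\kappa\ge2$, the mean value of $(\chi_1+\dots+\chi_r)/\theta_1$ is $(d-1)/12$.
\end{sumformula}

Unlike the untwisted formula, \eqref{eq:sum1} has no Siegel--Veech term, and it does not depend on the connected component of the stratum. It determines the whole spectrum in genus two: $\chi_1=2\theta_1/9$ for $\mathcal H(2)$ and $\chi_1=\theta_1/4$ for $\mathcal H(1,1)$. For $m_{\T^d}$ we compute only the mean, and not the value on each ergodic component.

We now describe the proofs and their sources. The twisted cocycle is the action of Rauzy moves on homology with coefficients in $\zeta$. Discarding the parts that clearly have zero exponents leaves a bundle $V_\zeta$ with a Hermitian form of signature $(q_+,q_-)$. For $\zeta\in\T_\pi^{2g}$ this is the structure found in \cite{RS25}, in dual form. The difficulty is that a typical $\zeta$ is not periodic, so periodic orbits of the renormalization give no direct information about it. We proceed in three steps.

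First, the \emph{group} generated by Rauzy loops contains Dehn twists about null-homologous curves. These fix every $\zeta$ and act on $V_\zeta$ by transvections. A computation with three letters shows that they act irreducibly whenever $2\zeta\ne0$. Dehn twists were used to study Rauzy--Veech groups in \cite{AMY18,Gut}, and the action of separating twists on twisted homology is studied in \cite{CP}. For the full mapping class group and characters of finite order, large monodromy is known from \cite{Loo,LLS}.

Second, we show that the stabilizer of $\zeta$ in this group constrains the Oseledets splitting (Theorem \ref{thm:criterion}). This criterion is in the tradition of \cite{GR,GM,AV07}. It is closest to the work of Bader and Furman \cite[Theorem 5.3]{BF14}, \cite{BF25}, who combine amenability with the independence of past and future. We give a short proof of the version we need, based on Ledrappier's invariance principle. For the Kontsevich--Zorich cocycle, the principle that monodromy accounts for all zero exponents is due to Filip \cite{Fil}.

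Third, we approximate Haar measure by torsion points and apply \cite{EKZ} to cyclic covers. This idea is from \cite{RS23}, where semicontinuity turns it into a lower bound. The irreducibility above gives continuity, in the spirit of Furstenberg and Kifer \cite{FK}, and hence an equality.

\section{Preliminaries}

We follow the notation of \cite{RS25}, and refer to \cite{Vee,Via} for Rauzy--Veech induction.

\subsection{Rauzy moves and the twisted cocycle}
Let $\mathcal A$ be the alphabet, and $\alpha_t,\alpha_b$ the last letters of the top and bottom rows of $\pi$. In the top arrow from $\pi$, the loser $\alpha_b$ is moved in the bottom row to the place just after the winner $\alpha_t$. The bottom arrow is symmetric. The Rauzy diagram is strongly connected, and every letter wins some arrow.

Let $F$ be the free group on $\mathcal A$. To an arrow $e$ we attach the automorphism $\vartheta_e$ of $F$ that sends the loser to $\alpha_b\alpha_t$ and fixes the other letters. For a path $\gamma=e_1\cdots e_k$ put $\vartheta_\gamma=\vartheta_{e_1}\circ\dots\circ\vartheta_{e_k}$.

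A point $\zeta\in\T^d$ defines a character $z$ of $F$ by $z(\alpha)=z_\alpha=e^{2\pi i\zeta_\alpha}$. The Fox derivative $D_\zeta\colon F\to\C^{\mathcal A}$, with values in row vectors, is given by
\[
D_\zeta(\alpha)=e_\alpha,\qquad D_\zeta(ww')=D_\zeta(w)+z(w)D_\zeta(w').
\]
For $\vartheta\in\mathrm{Aut}(F)$, let $B_\vartheta\zeta$ be the point with character $z\circ\vartheta$, and let $\tw_\vartheta(\zeta)$ be the matrix with rows $D_\zeta(\vartheta\alpha)$. The chain rule reads
\[
D_\zeta(\vartheta w)=D_{B_\vartheta\zeta}(w)\,\tw_\vartheta(\zeta).
\]
For an arrow, the loser's row is $e_{\alpha_b}+z_{\alpha_b}e_{\alpha_t}$. Hence for $\vartheta=\vartheta_\gamma$ we recover the Rauzy--Veech matrix $B_\gamma$ and the twisted matrix $\tw_\gamma(\zeta)$ of \cite{RS25}. The latter has determinant of modulus one and is dominated entrywise by $B_\gamma$, so
\begin{equation}\label{eq:bound}
\|\tw_\gamma(\zeta)^{\pm1}\|\le\|B_\gamma\|^d .
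\end{equation}
Since the Zorich cocycle is log-integrable \cite{Zor96}, so is the twisted one, uniformly in $\zeta$.

We work with the \emph{dual cocycle} $v\mapsto v\,\tw_\vartheta(\zeta)^{-1}$. Its exponents are those of $(\tw^*)^{-1}$, that is, the negatives of those of $\tw$.

Let $\Gamma_\pi\subset\mathrm{Aut}(F)$ be the group generated by the $\vartheta_\gamma$ with $\gamma$ a loop at $\pi$. By strong connectivity, $\Gamma_\pi=\vartheta_\gamma\Gamma_{\pi'}\vartheta_\gamma^{-1}$ for each path $\gamma$ from $\pi$ to $\pi'$. Likewise, invariant families correspond bijectively to $\Gamma_\pi$-invariant probability measures $\nu_\pi$.

\subsection{The surface}\label{ss:surface}
Let $S_\pi$ be the oriented surface made of a square and $d$ bands. The band $\alpha$ joins position $\pi_t(\alpha)$ on the top side to position $\pi_b(\alpha)$ on the bottom side. Up to homeomorphism, $S_\pi$ is the suspension surface $X$ with a disc removed around each singularity. We identify $\pi_1(S_\pi)$ with $F$: the loop $\alpha$ leaves the square through the top and follows band $\alpha$. It is freely homotopic to a simple curve $c_\alpha$.

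Two letters \emph{cross} if they appear in opposite orders in the two rows. Their curves then meet once, and otherwise they are disjoint. Up to sign, the matrix $\Omega_\pi$ is the intersection matrix of these curves. Therefore the torus $\T_\pi^{2g}$, defined by the image of $\Omega_\pi$, consists of the characters that are trivial on $\partial S_\pi$.

An arrow $e\colon\pi\to\pi'$ slides one foot of the losing band along the winning band. This gives an orientation-preserving homeomorphism $S_{\pi'}\to S_\pi$ that induces $\vartheta_e$. We say that a mapping class \emph{belongs to} $\Gamma_\pi$ if the outer automorphism it induces has a representative in $\Gamma_\pi$.

\subsection{A Markov model}\label{ss:markov}
The first letter $A$ of the top row never changes, and it wins some arrow. So we can, and do, \emph{fix $\pi\in\mathfrak R$ in which $A$ is last in the bottom row}. Then $A$ crosses every other letter.

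Choose a loop $\gamma_0$ at $\pi$ with positive matrix whose first and last arrows have different types. Let $\Delta_0\subset\Delta_\pi$ be the set of length vectors whose Rauzy path begins with $\gamma_0$. The first return map of the Zorich transformation to $\Delta_0$ has a countable set $\mathcal L$ of branches. Each branch is given by a loop at $\pi$ and maps onto $\Delta_0$. As $B_{\gamma_0}$ is positive, this map has bounded distortion \cite[Lemma 2.1]{AF}.

Its natural extension is therefore the shift $\sigma$ on $\mathcal X=\mathcal L^\Z$ with a measure $\mu$ of the following kind. Write $x^-=(x_n)_{n<0}$ and $x^+=(x_n)_{n\ge0}$, and let $\mu^\pm$ be the marginals. Then every symbol has positive measure, and for some $K$
\begin{equation}\label{eq:product}
K^{-1}\mu^-\times\mu^+\le\mu\le K\,\mu^-\times\mu^+ .
\end{equation}
For any loop $\gamma$ at $\pi$, both $\gamma_0$ and $\gamma_0\gamma\gamma_0$ are concatenations of branches. Hence
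\begin{equation}\label{eq:generate}
\text{the automorphisms $\vartheta_\ell$, $\ell\in\mathcal L$, generate $\Gamma_\pi$.}
\end{equation}
Inducing on $\Delta_0$ replaces $\mu_Z\otimes\nu$ by $\mu\times\nu_\pi$ and multiplies all exponents by $1/\mu_Z(\Delta_0)$.

\subsection{Lyapunov exponents}\label{ss:lyap}
For a log-integrable cocycle over an invertible system, we denote by $E_\chi$ the Oseledets spaces. The \emph{Lyapunov operator} $\Lambda$ acts on $E_\chi$ as multiplication by $\chi$. We use the following standard facts.
\begin{itemize}
\item A measurable invariant subbundle is $\Lambda$-invariant. The cocycles on the subbundle and on the quotient, with the induced norms, are log-integrable, and their spectra together make up the full spectrum.
\item If $\rho$ is a rational representation of the general linear group, the image of the cocycle under $\rho$ has Lyapunov operator $d\rho(\Lambda)$. It suffices to check this for tensor products and duals.
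\item If a measurable norm is invariant, all exponents vanish. If a measurable sesquilinear form is invariant, then $E_\chi$ and $E_{\chi'}$ are orthogonal unless $\chi+\chi'=0$. Both statements follow from Poincar\'e recurrence, with no integrability assumption on the norm or the form.
\end{itemize}

\section{Invariant structures}\label{sec:structures}

In this section $\zeta\ne0$ is fixed. We construct a large Lie algebra inside the Zariski closure of its stabilizer.

\subsection{Twisted homology}
Let $s_\zeta=(1-z_\alpha)_\alpha$ be the invariant section of \cite{RS25}. It satisfies $D_\zeta(w)\cdot s_\zeta=1-z(w)$. The surface $S_\pi$ retracts onto the wedge of the loops $\alpha$, so
\[
H_\zeta:=\{v\in\C^{\mathcal A}: v\cdot s_\zeta=0\}=H_1(S_\pi;\C_\zeta).
\]
The dual cocycle acts on $H_\zeta$ as the map induced by $\vartheta^{-1}$. Inner automorphisms act on it by scalars of modulus one.

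The space $H_\zeta$ carries the twisted intersection form $\omega$. On chains of the maximal abelian cover, $\omega(v,v')=\sum_h(v\cdot hv')z(h)$, where $h$ runs over the deck group. This form is skew-Hermitian and is preserved by the dual cocycle. Let $R_\zeta$ be its radical and put $V_\zeta=H_\zeta/R_\zeta$. The next lemma is classical.

\begin{lemma}\label{lem:signature}
The boundary components with $a_j=0$ form a basis of $R_\zeta$. The form $i\omega$ on $V_\zeta$ has signature $(q_+,q_-)$, up to order.
\end{lemma}
\begin{proof}
By Poincar\'e--Lefschetz duality, $R_\zeta$ is the kernel of the map to $H_1(S_\pi,\partial S_\pi;\C_\zeta)$. This kernel is the image of $H_1(\partial S_\pi;\C_\zeta)$. That group injects, since $H_2(S_\pi,\partial S_\pi;\C_\zeta)=0$ for $\zeta\neq0$. This proves the first claim.

By Hodge theory for unitary local systems \cite{Zuc}, $V_\zeta$ is the orthogonal sum of the spaces of square-integrable holomorphic and antiholomorphic twisted $1$-forms on $X$. The form is definite on each, with opposite signs. Up to conjugation, these spaces are $H^0(X,K_X\otimes\mathcal E_\pm)$, where $\mathcal E_\pm$ is a line bundle of degree $\sum_j\{\pm a_j\}$. If this degree is zero, $\mathcal E_\pm$ is a nontrivial flat unitary bundle. In all cases $H^0(X,\mathcal E_\pm^{-1})=0$, and Riemann--Roch gives the dimensions $q_\pm$.
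\end{proof}

\subsection{Dehn twists}
\begin{lemma}\label{lem:twist}
For every $\pi'\in\mathfrak R$ and every letter $\alpha$, the Dehn twist about $c_\alpha\subset S_{\pi'}$ belongs to $\Gamma_{\pi'}$.
\end{lemma}
\begin{proof}
Suppose first that $\alpha$ is last in the top row. Follow top arrows until the permutation returns to $\pi'$. The resulting automorphism sends $\beta$ to $\beta\alpha$ if $\beta$ is to the right of $\alpha$ in the bottom row, and fixes the other letters. Place the base point to the left of $c_\alpha$. The letters that move are then exactly the loops meeting $c_\alpha$, and each meets it once, just before returning to the base point. So this automorphism is the twist about $c_\alpha$ or its inverse. The case where $\alpha$ is last in the bottom row is symmetric.

In general, take a shortest path $\gamma$ from $\pi'$ to a permutation in which $\alpha$ ends one of the rows. The letter $\alpha$ does not lose along $\gamma$, so $\vartheta_\gamma(\alpha)=\alpha$. The corresponding homeomorphism therefore preserves the isotopy class of $c_\alpha$, and we conclude by conjugation.
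\end{proof}

Let $\mathcal S$ be the set of $w\in[F,F]$ that are freely homotopic in $S_\pi$ to a simple curve whose Dehn twist belongs to $\Gamma_\pi$. This set is $\Gamma_\pi$-invariant. Write $[w,w']=ww'w^{-1}w'^{-1}$, so that
\begin{equation}\label{eq:commutator}
D_\zeta([w,w'])=(1-z(w'))D_\zeta(w)-(1-z(w))D_\zeta(w').
\end{equation}

\begin{lemma}\label{lem:handle}
If $\gamma$ is a path from $\pi$ to $\pi'$ and $\alpha,\beta$ cross in $\pi'$, then $[\vartheta_\gamma\alpha,\vartheta_\gamma\beta]\in\mathcal S$.
\end{lemma}
\begin{proof}
In $S_{\pi'}$, the square and the bands $\alpha,\beta$ form a one-holed torus, whose boundary represents $[\alpha,\beta]^{\pm1}$. By the chain relation \cite[\S4.4]{FM}, the twist about this boundary is $(\tau_\alpha\tau_\beta)^6$, where $\tau_\alpha,\tau_\beta$ are the twists about $c_\alpha,c_\beta$. It belongs to $\Gamma_{\pi'}$ by Lemma \ref{lem:twist}. Now conjugate by $\vartheta_\gamma$.
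\end{proof}

Let $\mathcal U_\zeta\subset V_\zeta$ be the set of nonzero classes of the vectors $D_\zeta(w)$, $w\in\mathcal S$. For $u\in\mathcal U_\zeta$ put
\[
N_u(v)=\omega(v,u)\,u .
\]
A null-homologous simple curve lifts to disjoint closed curves in the maximal abelian cover, so $\omega(u,u)=0$. The twist about such a curve fixes every point of $\T^d$. It lifts to the product of the twists about all these closed curves. By the Picard--Lefschetz formula (compare \cite{CP}), it acts on $V_\zeta$ as $t(I\pm N_u)$ with $|t|=1$.

Let $G_\zeta\subset\mathrm{GL}_\R(V_\zeta)$ be the real Zariski closure of the image of the stabilizer of $\zeta$ in $\Gamma_\pi$. It contains the unipotent part $I\pm N_u$ of $t(I\pm N_u)$, and hence the group $\exp(\R N_u)$. Let $\g_\zeta\subset\mathfrak{su}(V_\zeta,\omega)$ be the real Lie algebra generated by the $N_u$. We have shown that
\begin{equation}\label{eq:inG}
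\g_\zeta\subset\mathrm{Lie}(G_\zeta).
\end{equation}
The family $\g_\zeta$ is measurable in $\zeta$, being spanned by countably many measurable sections. It is equivariant under $\Gamma_\pi$ because $\mathcal S$ is invariant.

\subsection{The Lie algebra generated by the twists}
\begin{prop}\label{prop:monodromy}
There are decompositions $V_\zeta=\bigoplus_jV^j$, orthogonal for $\omega$, and $\g_\zeta=\bigoplus_j\g^j$ with the following properties.
\begin{enumerate}
\item $\g^j$ acts irreducibly on $V^j$ and trivially on the other summands.
\item Either $\g^j=\mathfrak{su}(V^j,\omega)$, or $\g^j=\mathfrak{sp}(V^j_\R,\omega)$ for a real form $V^j_\R$ of $V^j$ on which $\omega$ is real.
\item If $2\zeta\ne0$, there is at most one summand.
\item If $2\zeta=0$, the form $i\omega$ has as many positive as negative squares on each $V^j$.
\end{enumerate}
\end{prop}
\begin{proof}
We may replace $\zeta$ by any point of its $\Gamma_\pi$-orbit. For $\alpha\ne A$, the twist about $c_\alpha$ replaces $z_A$ by $z_Az_\alpha^{\pm1}$. So we may assume that $z_A\neq1$, and that $z_A^2\ne1$ if $2\zeta\ne0$. The vectors
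\[
u_\alpha:=D_\zeta([A,\alpha])=(1-z_\alpha)e_A-(1-z_A)e_\alpha,\qquad\alpha\ne A,
\]
then form a basis of $H_\zeta$. By Lemma \ref{lem:handle}, $[A,\alpha]\in\mathcal S$. Thus $\mathcal U_\zeta$ spans $V_\zeta$.

\medskip\noindent\textbf{The decomposition.}
Join $u,u'\in\mathcal U_\zeta$ by an edge when $\omega(u,u')\ne0$. Let the $V^j$ be the spans of the connected components of this graph. They are mutually orthogonal and span the nondegenerate space $V_\zeta$. So their sum is direct and each is nondegenerate. Let $\g^j$ be generated by the $N_u$ with $u\in V^j$.

A nonzero $\g^j$-invariant complex subspace of $V^j$ contains a vector $v$ with $\omega(v,u)\ne0$ for some $u$ in the component. It then contains $u$, and by connectedness the whole component. This proves (1).

If $2\zeta=0$, the form $\omega$ and the vectors of $\mathcal U_\zeta$ are real. Each $V^j$ is then the complexification of a real symplectic space, which proves (4).

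\medskip\noindent\textbf{Proof of (3).}
Let $\alpha,\beta\ne A$ with $\pi_t(\alpha)<\pi_t(\beta)$. Follow bottom arrows from $\pi$. The letter $A$ always wins and the bottom row is fixed. The other letters rotate cyclically in the top row, and each is multiplied by $A$ on the left when it loses.

After $k$ full turns, the images of $\alpha,\beta$ are $A^k\alpha,A^k\beta$. Just after the next loss of $\beta$, they are $A^k\alpha,A^{k+1}\beta$, and the order of $\alpha$ and $\beta$ in the top row is reversed. At one of these two moments $\alpha$ and $\beta$ cross. By Lemma \ref{lem:handle}, there is $\epsilon\in\{0,1\}$ such that
\[
w_k:=[A^k\alpha,A^{k+\epsilon}\beta]\in\mathcal S\qquad\text{for all }k\ge0 .
\]
A vector of $H_\zeta$ is determined by its coordinates other than the $A$-th. Hence \eqref{eq:commutator} gives
\[
(1-z_A)D_\zeta(w_k)=-z_A^k(1-z_A^{k+\epsilon}z_\beta)\,u_\alpha+z_A^{k+\epsilon}(1-z_A^kz_\alpha)\,u_\beta .
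\]
The numbers $1,z_A,z_A^2$ are distinct, so both coefficients are nonzero for some $k\in\{0,1,2\}$.

Suppose the classes of $u_\alpha$ and $u_\beta$ were nonzero and lay in different summands. The class of $D_\zeta(w_k)$ would then be an element of $\mathcal U_\zeta$ lying in no summand, which is impossible. Since the classes of the $u_\alpha$ span $V_\zeta$, there is at most one summand.

\medskip\noindent\textbf{Proof of (2).}
The complexification $\g^j_\C\subset\mathfrak{sl}(V^j)$ is irreducible, hence semisimple, and it is normalized by a transvection $I+N_u$. By \cite[Theorem 1.4]{Kat}, an irreducible semisimple Lie algebra normalized by a transvection is $\mathfrak{sl}(V^j)$ or $\mathfrak{sp}(V^j,b)$ for a complex symplectic form $b$. In the first case $\g^j=\mathfrak{su}(V^j,\omega)$ by dimension.

In the second case, define an antilinear map $J$ by $b(v,v')=\omega(v,Jv')$. It commutes with $\g^j$, so $J^2$ is a scalar. It also preserves the image $\C u$ of $N_u$, so this scalar is positive. After rescaling, $J^2=I$, and the fixed space $V^j_\R$ is an invariant real form. By Schur's lemma, the restriction of $\omega$ to $V^j_\R$ is proportional to that of $b$. Being both skew-symmetric and skew-Hermitian, it is real. Thus $\g^j\subset\mathfrak{sp}(V^j_\R,\omega)$, with equality by dimension.
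\end{proof}

\section{A simplicity criterion}\label{sec:criterion}

Let $(\mathcal X,\mu)$ be as in \S\ref{ss:markov} and let $(Y,\nu)$ be a standard probability space. For each $\ell\in\mathcal L$, let $f_\ell$ be an automorphism of $(Y,\nu)$ and let $M_\ell\colon Y\to\mathrm{GL}(N,\R)$ be measurable. Consider
\[
T(x,y)=(\sigma x,f_{x_0}y),\qquad M(x,y)=M_{x_0}(y),
\]
and assume that $\log\|M^{\pm1}\|\in L^1(\mu\times\nu)$. We write $M^{(n)}$ for the iterated cocycle. By composition, $f_w$ and $M_w(y)$ are defined for all $w$ in the free group $\mathbb F$ on $\mathcal L$. Let $G_y$ be the Zariski closure of the group $\{M_w(y):w\in\mathbb F,\ f_wy=y\}$.

\begin{lemma}\label{lem:ergodic}
If $\mathbb F$ acts ergodically on $(Y,\nu)$, then $T$ is ergodic.
\end{lemma}
\begin{proof}
Take a bounded function of $y$ and finitely many $x_n$. Its forward Birkhoff limit depends only on $(x^+,y)$, and its backward limit only on $(x^-,y)$. The two agree almost everywhere, so by \eqref{eq:product} they depend only on $y$. The limit is then invariant under every $f_\ell$, and so is constant. Such functions are dense in $L^2$.
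\end{proof}

The next lemma is where we pass from positive words to the whole group $\mathbb F$.

\begin{lemma}\label{lem:span}
Let $\rho$ be a rational representation of $\mathrm{GL}(N,\R)$ on a real space $W$. Let $U(x^+,y)\subset W$ be a measurable $\rho(M)$-invariant family of $k$-dimensional subspaces. Then the following holds for almost every $(x^+,y)$. If a subspace $L\subset W$ meets $U(\,\cdot\,,y)$ nontrivially $\mu^+$-almost surely, then
\[
L\cap\rho(h)U(x^+,y)\ne0\qquad\text{for all }h\in G_y .
\]
\end{lemma}
\begin{proof}
Let $\mathcal K(y)\subset\bigwedge^kW$ be the smallest subspace containing the line $\bigwedge^kU(x^+,y)$ for $\mu^+$-almost every $x^+$. It is the range of the $\mu^+$-average of the orthogonal projections onto these lines, so it is measurable in $y$.

Invariance says that $\rho(M_\ell(y))U(\ell x^+,y)=U(x^+,f_\ell y)$. By \eqref{eq:product}, the shift sends the restriction of $\mu^+$ to $\{x_0=\ell\}$ to a measure equivalent to $\mu^+$. Therefore, for almost every $y$,
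\[
\mathcal K(f_\ell y)\subset\textstyle\bigwedge^k\rho(M_\ell(y))\,\mathcal K(y).
\]
Since $f_\ell$ preserves $\nu$, the dimensions of the two sides have the same integral. So equality holds almost everywhere. It then holds with any $w\in\mathbb F$ in place of $\ell$, and hence $G_y$ preserves $\mathcal K(y)$.

A $k$-plane meets $L$ nontrivially exactly when its Pl\"ucker vector has zero wedge product with that of $L$. This condition is linear. Under the hypothesis it holds on all of $\mathcal K(y)$, which contains $\bigwedge^k\rho(h)U(x^+,y)$.
\end{proof}

We use two known theorems about a measurable linear cocycle over an invertible ergodic probability-preserving map $T$.

\medskip\noindent\textbf{Amenable reduction} (Zimmer \cite[\S9.2]{Zim}). The cocycle is measurably cohomologous to one with values in an amenable real algebraic subgroup.

\medskip\noindent\textbf{Invariance principle} (Ledrappier \cite{Led}; see also \cite{AV10}). Suppose that the cocycle is log-integrable and that all its exponents are equal. Let $\mathcal F$ be a $\sigma$-algebra with $T^{-1}\mathcal F\subset\mathcal F$ whose iterates generate, and suppose the cocycle is $\mathcal F$-measurable. Then every invariant measurable family of probability measures on projective space is $\mathcal F$-measurable mod $0$. In particular this holds for every invariant line field.

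\begin{thm}\label{thm:criterion}
Suppose that $\mathbb F$ acts ergodically on $(Y,\nu)$. Then for almost every $(x,y)$, the centralizer of $\Lambda(x,y)$ in $G_y$ is amenable.
\end{thm}
\begin{proof}
By Lemma \ref{lem:ergodic} and amenable reduction, there are a measurable map $C$ and an amenable algebraic group $P$ such that $(C\circ T)^{-1}MC\in P$. By Chevalley's theorem, $P$ is the stabilizer of a line $\xi_0$ in some rational representation $(\rho,W)$. Then $\xi=\rho(C)\xi_0$ is an invariant line field, and the stabilizer of $\xi(x,y)$ is amenable. It suffices to show that the centralizer fixes this line.

The line field $\xi$ lies in a single Oseledets space $W_\chi$ of $\rho(M)$. Write $W_{<\chi}$, $W_{\le\chi}$, and so on, for the corresponding sums of Oseledets spaces. The spaces $W_{<\chi}$ and $W_{\le\chi}$ are defined by forward growth, so they depend only on $(x^+,y)$. Choose orthonormal frames of $W_{\le\chi}/W_{<\chi}$ that depend only on $(x^+,y)$. In these frames the quotient cocycle is a log-integrable function of $(x^+,y)$, and all its exponents equal $\chi$. By the invariance principle,
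\[
U^+:=\xi\oplus W_{<\chi}
\]
depends only on $(x^+,y)$. The same argument for $T^{-1}$ shows that $U^-:=\xi\oplus W_{>\chi}$ depends only on $(x^-,y)$.

We have $U^+\cap U^-=\xi\ne0$ almost everywhere. By \eqref{eq:product} and Fubini's theorem, for almost every $(x^-,y)$ the space $U^-(x^-,y)$ meets $U^+(\,\cdot\,,y)$ nontrivially $\mu^+$-almost surely. Lemma \ref{lem:span} now gives, at almost every $(x,y)$,
\[
\rho(h)U^+\cap U^-\neq0\qquad\text{for all }h\in G_y .
\]
If $h$ commutes with $\Lambda(x,y)$, then $\rho(h)$ preserves each Oseledets space of $W$. The intersection above is then $\rho(h)\xi\cap\xi$. Hence $\rho(h)\xi=\xi$.
\end{proof}

\section{Proof of Main Theorem}

\begin{proof}[Proof of Main Theorem]
The function $r$ and the conditions $\zeta\neq0$, $2\zeta\ne0$ are constant along orbits. So we may work in the Markov model, with $Y=\T^d\setminus\{0\}$ and $f_\ell=B_\ell$. By ergodic decomposition we may assume that $\nu_\pi$ is $\Gamma_\pi$-ergodic and gives no mass to $0$.

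The dual cocycle preserves the filtration $R_\zeta\subset H_\zeta\subset\C^{\mathcal A}$. On $\C^{\mathcal A}/H_\zeta$ it preserves the norm $|v\cdot s_\zeta|$. On $R_\zeta$ it permutes the basis of Lemma \ref{lem:signature}, up to scalars of modulus one. These two pieces contribute only zero exponents.

It remains to study the cocycle $M$ on $V_\zeta$. We write it in measurable orthonormal frames and regard it as a real cocycle. By \eqref{eq:generate}, the group $G_y$ of Section \ref{sec:criterion} is the group $G_\zeta$ of Section \ref{sec:structures}. The Oseledets spaces are complex subspaces. Since $\omega$ is invariant, it pairs $E_\chi$ with $E_{-\chi}$, and $\Lambda\in\mathfrak u(V_\zeta,\omega)$. In particular the spectrum is symmetric, so $\tw$ and $(\tw^*)^{-1}$ have the same spectrum.

\medskip\noindent\textbf{Claim.} $\Lambda\in\g_\zeta$ almost everywhere.

\medskip
The subbundle $\g_\zeta$ is invariant under the adjoint cocycle, hence under its Lyapunov operator $\mathrm{ad}\,\Lambda$. As $\g_\zeta$ is semisimple, $\Lambda=\Lambda'+c$ with $\Lambda'\in\g_\zeta$ and $c$ commuting with $\g_\zeta$. The $V^j$ are pairwise nonisomorphic irreducible modules, so $c$ acts on $V^j$ by a scalar $c_j$. This scalar is imaginary, because $c\in\mathfrak u(V_\zeta,\omega)$. It is also real, because on $V^j$ the operator $\Lambda$ has real eigenvalues and $\Lambda'$ has trace zero. So $c=0$, proving the claim.

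\medskip
Thus $V^j=\bigoplus_\chi E^j_\chi$, where $E^j_\chi=E_\chi\cap V^j$. If $\g^j=\mathfrak{su}(V^j,\omega)$, the centralizer of $\Lambda$ in $\g^j$ contains copies of
\[
\mathfrak{sl}(E^j_\chi)\ \ (\chi>0)\qquad\text{and}\qquad\mathfrak{su}(E^j_0,\omega).
\]
If $\g^j=\mathfrak{sp}(V^j_\R,\omega)$, the spaces $E^j_\chi$ are defined over $\R$, and the centralizer contains copies of
\[
\mathfrak{sl}(E^j_\chi\cap V^j_\R)\ \ (\chi>0)\qquad\text{and}\qquad\mathfrak{sp}(E^j_0\cap V^j_\R,\omega).
\]
By \eqref{eq:inG} and Theorem \ref{thm:criterion}, the centralizer contains no copy of $\mathfrak{sl}(2,\R)$. In both cases it follows that $\dim_\C E^j_\chi\le1$ for $\chi>0$, and that $i\omega$ is definite on $E^j_0$ (which may be zero).

Each pair $E^j_\chi\oplus E^j_{-\chi}$ has as many positive as negative squares. So the nonzero exponents on $V^j$ are simple, and the number of positive ones is the smaller entry of the signature of $V^j$.

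If $2\zeta\ne0$, there is at most one summand, and Lemma \ref{lem:signature} gives exactly $r$ positive exponents, all simple. If $2\zeta=0$, Proposition \ref{prop:monodromy}(4) shows that the number of positive exponents is $\frac12\dim V_\zeta=r$.
\end{proof}

\begin{proof}[Proof of the Corollary]
On $\T^{2g}_\pi$ we have $r=g-1$ and $d-2r=\kappa+1$. A nonzero class in $H_1(X;\Z)$ has nonzero intersection with some $c_\alpha$, so its $\Gamma_\pi$-orbit is infinite by Lemma \ref{lem:twist}. By Fourier analysis, $\Gamma_\pi$ acts ergodically on $\T^{2g}_\pi$. Lemma \ref{lem:ergodic} then shows that the exponents are constant.

If $\kappa\geq2$, almost every $\zeta\in\T^d$ has all $a_j\ne0$. Then $r=g-1+\min\{k,\kappa-k\}$, and $d-2r=1+|\kappa-2k|$.
\end{proof}

\section{Proof of the Sum Formula}

We treat two cases together.
\begin{itemize}
\item[(a)] $Y=\T^{2g}_\pi$ and $Y_0=Y\setminus\{0\}$. We assume $g\ge2$, since for $g=1$ both sides of \eqref{eq:sum1} vanish.
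\item[(b)] $\kappa\ge2$, $Y=\T^d$ and $Y_0=\{\zeta: a_j\ne0\text{ for all }j\}$.
\end{itemize}
The set $Y_0$ is open, $\Gamma_\pi$-invariant, and of full measure for the Haar measure $m$ of $Y$. Over $Y_0$, the bundle $V_\zeta$, its induced norm and the maps $M_\ell$ are continuous, and $r$ is locally constant.

For a large prime $p$, let $\nu_p$ be the uniform measure on the points of order $p$ in $Y_0$. Only a fraction $O(1/p)$ of the $p$-torsion of $Y$ is omitted, so $\nu_p\to m$ weakly. For an invariant probability measure $\nu$ on $Y_0$, let $\Theta(\nu)$ be the mean of $(\chi_1+\dots+\chi_r)/\theta_1$.

\subsection{Continuity}
Let $E^u(x^-,\zeta)$ and $E^{cs}(x^+,\zeta)$ be the sums of the Oseledets spaces in $V_\zeta$ with positive and with nonpositive exponents, respectively. By the Main Theorem, $E^u$ has dimension $r$ and $E^{cs}$ has codimension $r$, for every invariant measure on $Y_0$.

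\begin{lemma}\label{lem:transverse}
For $m$-almost every $\zeta$ and every $r$-dimensional complex subspace $L\subset V_\zeta$, we have $L\cap E^{cs}(x^+,\zeta)=0$ for $\mu^+$-almost every $x^+$.
\end{lemma}
\begin{proof}
Put $Z(L,\zeta)=\{x^+:L\cap E^{cs}(x^+,\zeta)\ne0\}$ and $\phi(\zeta)=\max_L\mu^+(Z(L,\zeta))$. The maximum exists by upper semicontinuity in $L$.

We first show that $\phi<1$ almost everywhere. Otherwise Lemma \ref{lem:span} gives $\zeta$ with $2\zeta\ne0$, and subspaces $L$ and $E$ of complementary dimensions, such that $L\cap hE\ne0$ for all $h\in G_\zeta$. This condition is the vanishing of a complex polynomial in $h$. By \eqref{eq:inG} and Proposition \ref{prop:monodromy}, it holds for all $h$ in a group $\mathbf G$ equal to $\mathrm{SL}(V_\zeta)$ or to a complex symplectic group.

Such a group is transitive on $\mathbb P(V_\zeta)$. So the triples $(h,[v],[v'])\in\mathbf G\times\mathbb PE\times\mathbb PL$ with $h[v]=[v']$ form a variety of dimension $\dim\mathbf G-1$. It cannot project onto $\mathbf G$, a contradiction.

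Now let $\zeta$ be typical, and suppose that $Z=Z(L,\zeta)$ has positive measure. Let $\zeta_n$ be the torus coordinate of $T^n(x,\zeta)$. By martingale convergence, for almost every $x^+\in Z$ the relative measure of $Z$ in the cylinder $[x_0\dots x_{n-1}]$ tends to $1$. By \eqref{eq:product} and the invariance of $E^{cs}$, it follows that $\mu^+(Z(M^{(n)}L,\zeta_n))\to1$. Hence $\phi(\zeta_n)\to1$. But Poincar\'e recurrence gives $\liminf\phi(\zeta_n)\le\phi(\zeta)<1$ for almost every $x^+$.
\end{proof}

\begin{prop}\label{prop:continuity}
$\Theta(\nu_p)\to\Theta(m)$ as $p\to\infty$.
\end{prop}
\begin{proof}
Let $\Theta'(\nu)$ be the mean sum of the positive exponents of $M$ in the Markov model. It is a fixed multiple of $\Theta(\nu)$. For an $r$-plane $L\subset V_\zeta$ with unit Pl\"ucker vector $\hat L$, set
\[
\delta_n(x^+,\zeta,L)=\log\|{\textstyle\bigwedge^r}M^{(n)}\|-\log\|({\textstyle\bigwedge^r}M^{(n)})\hat L\|\ \ge0,
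\]
\[
\Phi_n(\zeta)=\int\log\|{\textstyle\bigwedge^r}M^{(n)}\|\,d\mu^+,\qquad\Psi_n(\zeta)=\max_L\int\delta_n(x^+,\zeta,L)\,d\mu^+ .
\]
By \eqref{eq:bound}, both integrands are dominated by the $n$-th Birkhoff sum of a fixed integrable function of $x_0$. So $\Phi_n$ and $\Psi_n$ are continuous on $Y_0$ and uniformly $O(n)$.

For any invariant $\nu$ on $Y_0$, the number $n\Theta'(\nu)$ is the mean logarithmic expansion of $\bigwedge^rE^u$ under $M^{(n)}$. Since $E^u$ depends only on $(x^-,\zeta)$, \eqref{eq:product} yields
\[
0\le\int\Phi_n\,d\nu-n\Theta'(\nu)=\int\delta_n\big(x^+,\zeta,E^u(x^-,\zeta)\big)\,d\mu\,d\nu\le K\int\Psi_n\,d\nu .
\]
Apply this to $\nu_p$ and to $m$, and let $p\to\infty$. We get, for every $n$,
\[
\limsup_{p\to\infty}|\Theta'(\nu_p)-\Theta'(m)|\le\frac Kn\int\Psi_n\,dm .
\]

It remains to show that $\Psi_n(\zeta)/n\to0$ for $m$-almost every $\zeta$. Let $L_n$ realize the maximum, and pass to any subsequence along which $L_n\to L$. The top exponent of $\bigwedge^rM$ is simple. The vectors of slower growth form a hyperplane, and this hyperplane contains $\hat L$ only if $L\cap E^{cs}\neq0$.

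By Lemma \ref{lem:transverse}, for almost every $x^+$ the vectors $\hat L_n$ eventually stay at a positive distance from this hyperplane. Hence $\delta_n(x^+,\zeta,L_n)/n\to0$. These functions of $x^+$ are dominated by Birkhoff averages, so they are uniformly integrable. Their integrals therefore tend to zero.
\end{proof}

\subsection{Cyclic covers}
For a translation surface $X$ of area one, let $N(X,R)$ be the sum of the areas of its maximal cylinders of circumference less than $R$. Marked points do not affect this sum.

Let $\eta$ be an $\mathrm{SL}(2,\R)$-invariant probability measure on a stratum whose cone angles are $2\pi n_i$. The Siegel--Veech constant $c(\eta)<\infty$ is defined by $\int N(X,R)\,d\eta=c(\eta)\pi R^2$. By \cite[Theorem 1]{EKZ}, the mean sum of the nonnegative Kontsevich--Zorich exponents is
\begin{equation}\label{eq:EKZ}
\frac1{12}\sum_i\Big(n_i-\frac1{n_i}\Big)+\frac{\pi^2}3\,c(\eta).
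\end{equation}
The hypotheses of that theorem hold for all ergodic $\eta$ by \cite{EM,AMY13}, and the general case follows by averaging.

\begin{proof}[Proof of the Sum Formula]
Let $\eta_0$ be the Masur--Veech probability measure on the component associated with $\mathfrak R$. Choose $X$ according to $\eta_0$ and a character $\zeta$ according to $\nu_p$. Let $X_\zeta\to X$ be the associated cyclic cover of degree $p$, rescaled to area one. Its law $\eta_p$ is $\mathrm{SL}(2,\R)$-invariant. We evaluate each term of \eqref{eq:EKZ} for $\eta_p$.

\medskip\noindent\textbf{Exponents.}
The Teichm\"uller flow on a finite cover of the component is a suspension of the natural extension of the Zorich map, with mean return time $\theta_1$ \cite{Vee,Zor96}. Its monodromy is given by the homeomorphisms of \S\ref{ss:surface}. The deck group splits the homology as
\[
H_1(X_\zeta;\C)=H_1(X;\C)\oplus\bigoplus_{k=1}^{p-1}V_{k\zeta}.
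\]
The lifted homeomorphisms act on $V_{k\zeta}$ by $M$, up to scalars of modulus one. Multiplication by $k$ preserves $\nu_p$. So the mean sum of the nonnegative exponents of $\eta_p$ is $(p-1)\Theta(\nu_p)+O(1)$, where the bounded term comes from $H_1(X;\C)$.

\medskip\noindent\textbf{Cylinders.}
Consider a cylinder of $X$ of circumference $t$. If $\zeta$ is trivial on its core curve, it lifts to $p$ cylinders of circumference $t/\sqrt p$ after rescaling. Otherwise it lifts to one cylinder of circumference $t\sqrt p$. In both cases the total rescaled area of the lifts equals the area of the original cylinder.

The core curve has nonzero period, so it is nonseparating and its homology class is primitive. The first case therefore has $\nu_p$-probability at most $2/p$ for large $p$. Hence
\[
\int N(X_\zeta,R)\,d\nu_p\le\frac2p\,N(X,R\sqrt p)+N(X,R/\sqrt p).
\]
Integrating over $X$ gives $c(\eta_p)\le(2+1/p)\,c(\eta_0)=O(1)$.

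\medskip\noindent\textbf{Cone angles.}
Put $n_j=m_j+1$. In case (a), the $j$-th singularity has $p$ preimages, each of angle $2\pi n_j$. In case (b), it has one preimage, of angle $2\pi pn_j$.

\medskip
Now divide \eqref{eq:EKZ} by $p-1$, let $p\to\infty$, and use Proposition \ref{prop:continuity}. In case (a) we obtain
\[
\Theta(m)=\frac1{12}\sum_j\Big(n_j-\frac1{n_j}\Big),
\]
which is \eqref{eq:sum1}. In case (b) we obtain $\Theta(m)=\frac1{12}\sum_jn_j=\frac1{12}(2g-2+\kappa)=\frac1{12}(d-1)$.
\end{proof}

\section{Appendix}
We show that simplicity can fail at twists of order two.

\begin{example}\upshape
Let $\pi=\left(\begin{smallmatrix}ABCDEFG\\GFEDCBA\end{smallmatrix}\right)$. Then $g=3$, $\kappa=2$, and $X$ is hyperelliptic with eight Weierstrass points. The group $\Gamma_\pi$ acts by mapping classes that commute with the hyperelliptic involution, and it induces all permutations of these eight points \cite{AMY18}.

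Let $Y'$ be the set of four-element sets $Q$ of Weierstrass points. Let $E_Q$ be the double cover of the sphere branched over the image of $Q$. The fiber product of $E_Q$ and $E_{Q^c}$ is an unramified double cover of $X$. It defines a character $\zeta(Q)=\zeta(Q^c)\in\T^6_\pi$ of order two, and
\[
V_{\zeta(Q)}=H_1(E_Q;\C)\oplus H_1(E_{Q^c};\C).
\]
The mapping classes in $\Gamma_\pi$ descend to the sphere, so this splitting is equivariant over $Y'$.

The group $\Gamma_\pi$ is transitive on $Y'$. By Lemma \ref{lem:ergodic}, the two exponents on $H_1(E_Q;\C)$ do not depend on $Q$. In particular they agree with those on $H_1(E_{Q^c};\C)$. Let $\nu_\pi$ be the uniform measure on the $35$ characters $\zeta(Q)$. Here $r=2$, so by the Main Theorem the spectrum is
\[
\chi_1=\chi_2>0=0=0>-\chi_2=-\chi_1 .
\]
\end{example}

\end{document}
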